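\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\R}{\mathbf R}

\begin{document}

\title{Ulam's Problem in High Dimension\\ and the Brunet-Derrida Correction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The longest increasing chain among $n$ uniform points of $[0,1]^d$ has length asymptotic to $c_dn^{1/d}$. Bollob\'as and Winkler showed in 1988 that $0<e-c_d=O(d^{-1}\log d)$. We prove that, as $d\to\infty$,
\[
c_d=e-\frac{2\pi^2e}{d^2\,(\log d+3\log\log d+O(1))^2}.
\]
The same relative correction to the first moment bound holds for the order defined by any proper convex cone, uniformly in the cone. This includes the causal order of Minkowski space. The proof treats the set of points reached by long chains as a noisy pulled front.
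\end{abstract}

\section{Longest chains and the Bollob\'as-Winkler constant}

This paper concerns the longest chain in a Poisson process $\Pi$ of intensity one on $\R^d$, $d\ge2$. Fix a convex body $B\subset\R^{d-1}$, with volume $|B|>0$, and put
\begin{equation}
K=\{(t,z):\ t\ge0,\ z\in tB\},\qquad \tau(t,z)=t .
\end{equation}
We call $\tau$ time, and write $x\prec y$ if $y-x\in K\setminus\{0\}$. Let
\begin{equation}\label{Hdef}
H(t)=\max\{n:\ 0\prec x_1\prec\dots\prec x_n,\ x_i\in\Pi,\ \tau(x_n)\le t\}.
\end{equation}
This is the largest number of points that can be collected by time $t$ along a path whose velocity stays in $B$. The ratio $H(t)/t$ converges in probability to a constant $h(B)$. The expected number of chains of length $n$ in (\ref{Hdef}) is $((d-1)!\,|B|\,t^d)^n/(dn)!$, so
\begin{equation}\label{first}
h(B)\le\bar h(B):=\frac ed\big((d-1)!\,|B|\big)^{1/d}.
\end{equation}
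We ask how much is lost in (\ref{first}).

There are two main examples. If $B$ is a simplex, then $\prec$ is the coordinatewise order in a suitable basis. If $B$ is the unit ball, then $\prec$ is the causal order of Minkowski space. Let $c_dn^{1/d}$ and $m_dn^{1/d}$ be the asymptotic lengths of the longest chain among $n$ uniform points of, respectively, the cube and a causal interval. In these two cases
\begin{equation}\label{examples}
\frac{h}{\bar h}=\frac{c_d}{e},\qquad\mbox{respectively}\qquad
\frac{h}{\bar h}=\frac{m_d}{\bar m_d},\quad \bar m_d=\frac{2^{1-1/d}\,e\,(d!)^{1/d}}{d}.
\end{equation}
The existence of $h$ and the identities (\ref{examples}) are checked in Section \ref{sec:conc}.

For $d=2$ this is Ulam's problem on increasing subsequences. Hammersley \cite{Ham} proved that $c_2$ exists, and $c_2=2$ by the work of Logan and Shepp \cite{LS} and of Vershik and Kerov \cite{VK}. The problem in higher dimension was raised by Steele \cite{Ste}, and arose again as the height of Winkler's random orders \cite{Win}. Bollob\'as and Winkler \cite{BW} proved that $c_d$ exists and that
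\begin{equation}\label{BWbound}
\frac{d^2}{(d!)^{1/d}\,\Gamma(1/d)}\le c_d<e .
\end{equation}
The left side is the rate of the greedy chain, and equals $e-(e/2+o(1))d^{-1}\log d$. Concentration of the length was established in \cite{BB92} and \cite{Tal}, and numerical estimates for $3\le d\le6$ are given in \cite{BGKM}. No value of $c_d$ with $d\ge3$ is known. We know of no earlier result that improves the order of the gap in (\ref{BWbound}).

For Minkowski space, Brightwell and Gregory \cite{BrG} and Bollob\'as and Brightwell \cite{BB91} obtained the corresponding bounds
\begin{equation}
\frac{2^{1-1/d}}{\Gamma(1+1/d)}\le m_d\le\bar m_d .
\end{equation}
These tend to $2$ from opposite sides, so they do not decide whether $m_d$ ever differs from $m_2=2$.

Our approach comes from front propagation. Brunet and Derrida \cite{BD} predicted that a pulled front carried by $N$ particles is slower than its linearization by an amount proportional to $\pi^2/\log^2N$. It was later argued in \cite{BDMM} that $\log N$ should be replaced by $\log N+3\log\log N$. Mueller, Mytnik and Quastel \cite{MMQ} proved the first prediction for the KPP equation with noise. Their idea is to compare the front with an equation killed at a moving boundary. The distance from that boundary to the saturated region is fixed by the mass of one particle, and the speed is read off from a sine profile across the strip between them. For branching particle systems see \cite{BG}, \cite{BBS} and \cite{Mai}. The closest precedent for longest paths is due to Mallein and Ramassamy \cite{MR}, who found a Brunet-Derrida correction in sparse Barak-Erd\H os graphs.

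The problem (\ref{Hdef}) has no parameter $N$. We will see that the dimension produces one, and that its value depends on the time scale of the front itself.

\begin{theorem}\label{main}
There are absolute constants $C$ and $d_0$ such that, for every $d\ge d_0$ and every convex body $B\subset\R^{d-1}$,
\begin{eqnarray}
\frac{h(B)}{\bar h(B)}&\ge&1-\frac{2\pi^2}{d^2(\log d+3\log\log d-C)^2},\label{lower}\\
\frac{h(B)}{\bar h(B)}&\le&1-\frac{2\pi^2}{d^2(\log d+3\log\log d+C)^2}.\label{upper}
\end{eqnarray}
\end{theorem}

By (\ref{examples}) and Stirling's formula, the theorem gives the following.

\begin{cor}
As $d\to\infty$,
\begin{eqnarray*}
e-c_d&=&\frac{2\pi^2e}{d^2\log^2d}\Big(1-\frac{6\log\log d}{\log d}+O\Big(\frac1{\log d}\Big)\Big),\\
\log\frac{m_d}2&=&\frac{\log(\pi d/2)}{2d}+\frac1{12d^2}-\frac{2\pi^2+o(1)}{d^2\log^2d}.
\end{eqnarray*}
In particular, $m_d>m_{d+1}>2$ for all large $d$.
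\end{cor}

{\it Remark on uniformity.} To make (\ref{upper}) uniform in $B$ we use the solution of Bourgain's slicing problem by Klartag and Lehec \cite{KL}, which builds on work of Guan \cite{Gua}. It enters only through (\ref{slicing}). For the simplex and the ball that inequality is an elementary computation.

{\it Remark on monotonicity.} The theorem shows that $c_{d'}>c_d$ when $d$ is large and $d'\ge d+C'd/\log d$. It is not precise enough to compare $c_{d+1}$ with $c_d$.

\medskip
The next section deduces Theorem \ref{main} from five lemmas. Sections \ref{sec:conc}--\ref{sec:mass} supply the tools, and the lemmas are proved in Sections \ref{sec:mass}--\ref{sec:ext}. The letters $c,C$ denote positive absolute constants which may change from line to line. The dimension is taken large, and all error terms as $d\to\infty$ are uniform in $B$.

\section{Outline of the proof}

\subsection{Comparison walk}

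Dilating $B$ amounts to changing the intensity, and multiplying the intensity by $\rho$ multiplies both $h$ and its first moment bound by $\rho^{1/d}$. So we may assume that
\[
|B|=1/(d-1)!\qquad\mbox{and that $\Pi$ has intensity $e^{-d}$}.
\]
The first moment bound is then $1/d$. Write
\begin{equation}
h=\frac1{d+\gamma},\qquad w_0=\tfrac12(\log d+3\log\log d).
\end{equation}
Theorem \ref{main} is equivalent to
\begin{equation}\label{goal}
\gamma=\frac{\pi^2}{2d\,w_0^2}\big(1+O(1/w_0)\big).
\end{equation}

With this normalization, $f(y)=e^{-\tau(y)}1_K(y)$ is a probability density. It factors as
\begin{equation}\label{factor}
f(t,z)=\phi(t)u_t(z),\qquad \phi(t)=\frac{t^{d-1}e^{-t}}{(d-1)!}\le1,
\end{equation}
where $u_t$ is the uniform density on $tB$. Let $S_n$ be the random walk from $0$ with step density $f$, let $f_n$ be the density of $S_n$, and set
\[
V_n=\tau(S_n)-dn .
\]
Whatever $B$ is, a step of $V$ is distributed as a sum of $d$ independent centered exponential variables. The Mecke formula gives, for $F\ge0$,
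\begin{equation}\label{m21}
E\sum_{0\prec x_1\prec\dots\prec x_n}F(x_1,\dots,x_n)=E\big[e^{V_n}F(S_1,\dots,S_n)\big],
\end{equation}
where the sum is over chains in $\Pi$. Likewise, the expected number of $j$-step chains from $0$ to a given point $y$, with their $j-1$ intermediate points in $\Pi$, is
\begin{equation}\label{Lambda}
\Lambda_j(y)=e^{d+\tau(y)-dj}f_j(y).
\end{equation}

Here is the heuristic reason for (\ref{goal}). The probability that $y$ can be reached in $j$ steps saturates at one, and $\Lambda_j$ is its linearization. Since $f_j$ is of size $j^{-d/2}e^{O(d)}$, the descendants of a single point saturate when $V$ has risen by about $\frac d2\log j$. This quantity plays the role of $\log N$. As in \cite{MMQ}, we replace saturation and discreteness by the two edges of a strip, here of width $dw$. Keeping $V$ in the strip costs $\pi^2/(2dw^2)$ per step, and this cost should be $\gamma$. The confined walk comes within $O(d)$ of a given edge about once in $dw^3$ steps. That is the relevant value of $j$, so $w=\frac12\log(dw^3)+O(1)=w_0+O(1)$.

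\subsection{Upper bound}\label{sec:up}

We count the endpoints of chains, each of them once. Let $\mathcal R_n$ be the set of points of $\Pi$ at which some $n$-step chain from $0$ ends. Put
\[
\theta=1-\frac3{2d},\qquad M_n=E\sum_{y\in\mathcal R_n}e^{-\theta(\tau(y)-dn)},\qquad M_0=1 .
\]
The parts of $\Pi$ before and after a given time are independent, so the Mecke formula gives $M_{n+m}\le M_nM_m$. This is a zero temperature form of the cascade bound of Comets and Vargas \cite{CV}. By Markov's inequality,
\[
P\big(H(kn(d+\gamma'))\ge kn\big)\le\big(e^{\theta\gamma'n}M_n\big)^k .
\]
Letting $k\to\infty$, and using $\theta<1$, we obtain
\begin{equation}\label{gammaM}
\gamma\ge-n^{-1}\log M_n\qquad\mbox{whenever }M_n<1 .
\end{equation}

For an absolute constant $A$, take
\begin{equation}\label{uppar}
w=w_0+A,\quad L=d(w-2),\quad b=\lceil dw^3/\pi^2\rceil,\quad r=\lceil w\rceil,\quad n=(r+1)b .
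\end{equation}
We separate the chains along which $V$ rises by more than $L$ within $3b$ steps from all the others. This corresponds to the splitting of the solution at the moving boundary in \cite{MMQ}. The two parts are controlled by the following lemmas.

\begin{lemma}\label{lem:sat}
The constant $A$ can be chosen so that, for $1\le j\le3b$,
\[
F_j:=E\sum_{y\in\mathcal R_j}e^{-\theta(\tau(y)-dj)}\,1\{\tau(y)-dj>L\}\le e^{-d}.
\]
\end{lemma}

\begin{lemma}\label{lem:strip}
Let $\mathcal D$ be the event that $V_{i+j}-V_i\le L$ whenever $0\le i<i+j\le n$ and $j\le3b$. Then
\[
E\big[e^{3V_n/(2d)};\mathcal D\big]\le\exp\{-(r+1)(w/2-C)\}.
\]
\end{lemma}

{\it Proof of the upper bound.} For each $y\in\mathcal R_n$ choose an $n$-step chain ending at $y$. If this chain satisfies the inequalities defining $\mathcal D$, we count it by (\ref{m21}). Otherwise it violates one of them, for some pair $(i,j)$, and we record only the points $x_i$, $x_{i+j}$ and $y$. The three connections take place in disjoint time intervals. Hence
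\[
M_n\le E\big[e^{3V_n/(2d)};\mathcal D\big]+\sum_{1\le j\le3b}\ \sum_{0\le i\le n-j}M_iF_jM_{n-i-j}.
\]
By (\ref{m21}), $M_i\le Ee^{3V_i/(2d)}\le e^{3i/d}$. Since $n\le d\log^4d$, the double sum is at most $n^2e^{3\log^4d}e^{-d}\le e^{-d/2}$. This is smaller than the bound in Lemma \ref{lem:strip}. So (\ref{gammaM}) yields
\[
\gamma\ge\frac{w/2-C}{b}\ge\frac{\pi^2}{2dw_0^2}\Big(1-\frac C{w_0}\Big),
\]
which proves (\ref{upper}). \qed

\subsection{Lower bound}\label{sec:low}

Now we keep only chains that stay in a moving strip and never cross it quickly. Such chains rarely meet again after they separate, so a second moment argument applies. Second moments of path counts in high dimension were used in \cite{CD}. The device of combining a weak second moment bound with concentration is due to Frieze \cite{Fri}.

The parameters $w$, $b$ and $n$ are given new values here. For an absolute constant $A'$, take
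\begin{equation}\label{lowpar}
w=w_0-A',\quad b=\lceil dw^3\rceil,\quad \gamma_1=\frac{\pi^2}{2dw^2}+\frac{\log8}b,\quad p=e^{-\gamma_1b},
\end{equation}
and let $n$ be the least multiple of $b$ with $n\ge d^{10}$. Note that $p\ge d^{-C}$. Put
\[
J=[w/5,4w/5],\qquad G(j)=\tfrac12\log(d+j)-2 .
\]

\begin{lemma}\label{lem:block}
The constant $A'$ can be chosen so that the following holds. For $x\in J$, let $R_k=x+(V_k-\gamma_1k)/d$. There is an event $\mathcal E_x$ of probability exactly $p$, determined by $V_1,\dots,V_b$ and jointly measurable in $x$, on which $R_b\in J$ and
\begin{equation}\label{blockineq}
-1\le R_l\le w+1,\qquad R_l+1\le G(l),\qquad R_l-R_k\le G(l-k)
\end{equation}
for all $0\le k\le l\le b$.
\end{lemma}

Set $\mathcal E_x=\emptyset$ for $x\notin J$. Given points $0=x_0\prec x_1\prec\dots\prec x_k$ of $\R^d$, with $k\le n$, write
\[
U_i=\tau(x_i)-(d+\gamma_1)i .
\]
Divide the steps into consecutive blocks of length $b$. We call the sequence {\it admissible} if the following conditions hold for all indices at which they make sense.
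\begin{itemize}
\item[(A1)] The time increments of each complete block satisfy $\mathcal E_x$, where $x=w/2+U_i/d$ and $i$ is the index at which the block starts.
\item[(A2)] $|U_i|\le d\log d$, and $U_{i+j}-U_i\le d\,G(j)$ for $j>d$.
\item[(A3)] $|U_{i+j}-U_i|\le\sqrt{dj}\,(\log d)^{3/4}$ for $1\le j\le d$.
\item[(A4)] $f_2(x_{i+2}-x_i)\le e^{-21d/20}$.
\end{itemize}
Every initial part of an admissible sequence is admissible.

\begin{lemma}\label{lem:adm}
The walk $(S_0,\dots,S_n)$ is admissible with probability at least $\frac12e^{-\gamma_1n}$.
\end{lemma}

\begin{lemma}\label{lem:ext}
Fix an admissible sequence.

(i) For $j\ge0$, the expected number of its admissible extensions by $j$ points of $\Pi$ is at most $d^{3d}$.

(ii) For $j\ge2$ and $z\in\R^d$, the expected number of its admissible extensions by $j-1$ points of $\Pi$ followed by $z$ is at most $e^{-cd}$.
\end{lemma}

{\it Proof of the lower bound.} Let $X=X(\Pi)$ be the number of admissible $n$-step chains in $\Pi$. By (\ref{m21}), (A2) and Lemma \ref{lem:adm},
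\[
EX\ge\tfrac12d^{-d}.
\]
By the Mecke formula, $EX^2\le EX\cdot\sup_\omega EX(\Pi\cup\omega)$, where $\omega=(x_0,\dots,x_n)$ ranges over admissible sequences.

Fix $\omega$, and cut an admissible chain in $\Pi\cup\omega$ at its visits to $\omega$. By (A3), every step of either sequence takes time $d+o(d)$. So a single step between two points of $\omega$ must go from some $x_k$ to $x_{k+1}$. Every other piece between consecutive visits is a detour of the kind in Lemma \ref{lem:ext}(ii). After the last visit comes an extension of the kind in (i).

Describe each detour by its two endpoints and its number of steps, for which there are at most $n^3$ choices. These data and the last visit determine which points of $\omega$ the chain uses, and at which indices. We integrate out the Poisson points from the last piece to the first. The bounds of Lemma \ref{lem:ext} are uniform in the preceding part of the chain, so
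\[
EX(\Pi\cup\omega)\le(n+1)\,d^{3d}\sum_{k\ge0}(n^3e^{-cd})^k\le d^{4d}.
\]
Therefore $P(X>0)\ge(EX)^2/EX^2\ge d^{-6d}$. With $t=(d+\gamma_1)n+d\log d$, this gives
\[
P(H(t)\ge n)\ge d^{-6d}.
\]
Apply the concentration inequality (\ref{tal}) below, with $u^2=28d\log d$. It shows that $H(t)>n-u\sqrt n$ with probability at least $1-d^{-d}$. Since $n\ge d^{10}$, Proposition \ref{prop:conc}(ii) gives
\[
h\ge\frac{EH(t)}t\ge\frac{1-d^{-4}}{d+\gamma_1}.
\]
Thus $\gamma\le\gamma_1+O(d^{-3})\le\frac{\pi^2}{2dw_0^2}(1+C/w_0)$, which proves (\ref{lower}). \qed

\section{Concentration}\label{sec:conc}

The facts in this section are standard, and $d$ is fixed throughout it.

\begin{prop}\label{prop:conc}
(i) For $t,u>0$ and integers $n\ge1$,
\begin{equation}\label{tal}
P(H(t)\ge n)\,P(H(t)\le n-u\sqrt n)\le e^{-u^2/4}.
\end{equation}

(ii) $H(t)/t$ converges in probability to $h=\sup_{t>0}EH(t)/t$.

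(iii) The identities (\ref{examples}) hold.
\end{prop}

\begin{proof}
(i) Talagrand's inequality (\cite{Tal}; see \cite[Theorem 7.7.1]{AS}) gives (\ref{tal}) for any function of finitely many independent variables with two properties. Changing one variable changes the function by at most $1$, and a value of at least $n$ can always be certified by $n$ of the variables. The longest chain in a list of independent points, each of which may be absent, has both properties. The Poisson process on $K\cap\{\tau\le t\}$ is a limit in total variation of such lists.

(ii) Take a longest chain up to time $s$, and continue it to a point at time $s$ using a fixed velocity in $B$. Starting afresh from there shows that $EH(s+t)\ge EH(s)+EH(t)$. Hence $EH(t)/t$ converges to its supremum. A median of $H(t)$ is $O(t)$, by the count of chains preceding (\ref{first}). So (i) implies $E|H(t)-EH(t)|=O(\sqrt t)$.

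(iii) Return to intensity one and the original $B$, and write $[0,z]=K\cap(z-K)$. In both examples the linear automorphisms of $K$ act transitively on its interior. So, for interior $z$, the longest chain in $[0,tz]$ is asymptotic to $at\,|[0,z]|^{1/d}$, where $a=c_d$ or $a=m_d$.

Among points with $\tau(z)=1$, the volume $|[0,z]|$ is largest at the central point $z_0$. For the simplex this is the arithmetic-geometric mean inequality. For the ball it holds because the volume is proportional to the $d$th power of the proper time. By compactness, $K\cap\{\tau\le1\}$ is covered by finitely many intervals $[0,z]$ with $z$ interior and $\tau(z)=1+\epsilon$. It also contains $[0,z_0]$. Therefore $h=a|[0,z_0]|^{1/d}$. This volume is $d^{-d}$ for the standard simplex and $2^{1-d}|B|/d$ for the ball, which gives (\ref{examples}).
\end{proof}

\section{Small deviations}\label{sec:small}

Let $W$ be a standard Brownian motion. For any starting point and any interval $I$ of length $u$,
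\begin{equation}\label{stay}
P(W_s\in I\mbox{ for all }s\le t)\le\frac4\pi e^{-\pi^2t/(2u^2)}.
\end{equation}
The theorem of Koml\'os, Major and Tusn\'ady \cite{KMT} couples the first $m$ partial sums of independent centered exponential variables with a Brownian motion, so that the largest error exceeds $C\log m+x$ with probability at most $Ce^{-cx}$. Take $m=bd$, rescale, and bound the oscillation of $W$ on intervals of length $1/d$. For $b\le d^2$ and $W_0=0$ we obtain a coupling with
\begin{equation}\label{kmt}
P\Big(\sup_{t\le b/d}\big|V_{\lfloor td\rfloor}/d-W_t\big|>\tfrac12\Big)\le Ce^{-cd}.
\end{equation}

The next lemma says that, over a time $w^3$, forbidding fast crossings of a strip of width $w$ costs only a constant factor. It is the source of the term $3\log\log d$ in (\ref{lower}).

\begin{lemma}\label{lem:bm}
There is an absolute $\delta\in(0,1)$ with the following property. Let $w$ be large, let $W_0=x\in[w/5,4w/5]$ and $T\in[w^3,w^3+1]$, and put
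\[
g(s)=w+\frac12\log\frac{1+s}{\delta w^3}.
\]
With probability at least $\frac14e^{-\pi^2T/(2w^2)}$, we have $W_T\in[w/4,3w/4]$ and
\[
0<W_t<w,\qquad W_t\le g(t),\qquad W_t-W_s\le g(t-s)\qquad(0\le s\le t\le T).
\]
\end{lemma}

\begin{proof}
Let $\lambda=\pi^2/(2w^2)$ and $\psi(y)=\sin(\pi y/w)$, and let $\zeta$ be the exit time from $(0,w)$. Brownian motion conditioned never to exit has a law $Q_x$ whose density up to time $t$ is
\[
e^{\lambda t}\,\frac{\psi(W_t)}{\psi(x)}\,1\{\zeta>t\}.
\]
Since $\psi(x)\ge\frac12$, it suffices to show that our event has $Q_x$-probability at least $\frac12$.

For $1\le j\le2\log w$ let $I_j=(0,j]\cup[w-j,w)$. By optional stopping, the $Q_y$-probability of visiting $I_j$ within time $w^2$ is at most $e^{\pi^2/2}\pi j/(w\psi(y))$. By (\ref{stay}), the $Q_x$-expectation of $1/\psi(W_t)$ is at most $8/\pi$ for every $t$. Therefore
\begin{equation}\label{visit}
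Q_x\big(W\mbox{ visits $I_j$ during }[t,t+\sigma]\big)\le C\frac jw\Big(1+\frac\sigma{w^2}\Big)
\end{equation}
for all $t,\sigma\ge0$ and all $x\in[w/5,4w/5]$.

Suppose that $W_t-W_s>g(t-s)$ for some $s\le t\le T$, and let $j=\lceil W_s+w-W_t\rceil$. Then
\[
W_s\le j,\qquad W_t\ge w-j,\qquad 1+t-s\le\sigma_j:=\delta w^3e^{-2(j-1)}.
\]
In particular $j\le2\log w$. Cover $[0,T]$ by at most $2w$ intervals of length $w^2$. In one of them the path visits $(0,j]$. After the first such visit it returns to $w/2$, and within a further time $w^2+\sigma_j$ it reaches $w-j$. By (\ref{visit}) and the strong Markov property, the probability of all this is at most
\[
\sum_{j\le2\log w}2w\cdot C\frac jw\cdot C\frac jw\Big(2+\frac{\sigma_j}{w^2}\Big)\le C\delta+o(1).
\]
If $W_t>g(t)$, then with $j=\lceil w-W_t\rceil\le2\log w$ the path visits $I_j$ before time $\sigma_j$. By (\ref{visit}), this too has probability at most $C\delta+o(1)$.

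Finally, $T/w^2\to\infty$, so the eigenfunction expansion shows that the $Q_x$-law of $W_T/w$ tends to $2\sin^2(\pi y)\,dy$, uniformly in $x$. This law gives $[\frac14,\frac34]$ the mass $\frac12+\frac1\pi$. Choosing $\delta$ small completes the proof.
\end{proof}

\section{The effective number of particles}\label{sec:mass}

We now show that the comparison walk spreads over a volume $j^{d/2}e^{O(d)}$ in $j$ steps, for every $B$.

\begin{lemma}\label{lem:dens}
(i) There is an absolute $C_0\ge1$ such that $\int f_j^{1/2}\le(C_0j)^{d/4}$ for all $j\ge1$.

(ii) $\int f_2^2\le3^{-d}$.

(iii) For $j\ge2$ and $t_1,\dots,t_j>0$, at every point of $\R^{d-1}$,
\[
u_{t_1}*\dots*u_{t_j}\le(e/j)^{(d-1)/2}\max_k|t_kB|^{-1}.
\]
\end{lemma}

\begin{proof}
(i) Let $Z$ be uniform on $B$. After a shear, which preserves volume and time, we may assume $EZ=0$. The theorem of \cite{KL} states that isotropic constants of convex bodies are bounded by an absolute constant. That is,
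\begin{equation}\label{slicing}
\det{\rm Cov}(Z)\le C^d|B|^2 .
\end{equation}
By (\ref{factor}), $S_1$ has the law of $(\xi,\xi Z)$, where $\xi$ has density $\phi$ and is independent of $Z$. Hence
\[
\det{\rm Cov}(S_1)=d\,(d(d+1))^{d-1}\det{\rm Cov}(Z)\le C^d .
\]
The Gaussian law maximizes entropy for a given covariance, so $-\int f_j\log f_j\le\frac d2\log(Cj)$. There is therefore a point $y_0$ with $f_j(y_0)\ge(Cj)^{-d/2}$. As a convolution of log-concave functions, $f_j$ is log-concave. Thus
\[
\sqrt{f_j(y)f_j(y_0)}\le f_j\big((y+y_0)/2\big).
\]
Integrating in $y$ gives $\int f_j^{1/2}\le2^d(Cj)^{d/4}$.

For (ii) and (iii) we use the sharp Hausdorff-Young inequality \cite{Bec}. With $\hat u(\eta)=\int u(z)e^{-2\pi i\eta\cdot z}dz$ on $\R^k$, $j\ge2$ and $q=j/(j-1)$, it reads
\begin{equation}\label{HY}
\int|\hat u|^j\le\big(q^{j-1}/j\big)^{k/2}\,\|u\|_q^j .
\end{equation}
Since $\int f^q=q^{-d}$, the case $j=4$, $k=d$ gives
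\[
\int f_2^2=\int|\hat f|^4\le(27/256)^{d/2}\le3^{-d}.
\]
The convolution in (iii) is continuous. By Fourier inversion and H\"older's inequality, it is bounded by $\prod_k\|\hat u_{t_k}\|_j$. Now use (\ref{HY}) in dimension $d-1$, with $q^{j-1}\le e$ and $\|u_t\|_q^j=|tB|^{-1}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:sat}]
Write $v=\tau(y)-dj$. The probability that $y$ can be reached in $j$ steps is at most $\min(1,\Lambda_j(y))\le\Lambda_j(y)^{1/2}$. By (\ref{Lambda}) and Lemma \ref{lem:dens}(i),
\[
F_j\le e^{-d}\int_{v>L}\big(e^{d+v}f_j(y)\big)^{1/2}e^{-\theta v}\,dy\le e^{-(\theta-1/2)L}(C_0j)^{d/4}.
\]
We have $j\le3b\le d\log^3d=e^{2w_0}$ and $(\theta-\frac12)L\ge\frac d2(w-2)-\frac32w$. With $A=6+\frac12\log C_0$, it follows that $F_j\le e^{-2d+3w/2}\le e^{-d}$.
\end{proof}

\section{Proof of Lemma \ref{lem:strip}}

The parameters are those of (\ref{uppar}). Convexity gives $w^3/(2u^2)\ge w/2-(u-w)$ for all $u>0$. We also have $b/d\ge w^3/\pi^2$. By (\ref{stay}) and (\ref{kmt}), from any starting point, the probability that $V/d$ stays for $b$ steps in a given interval of length $u\ge0$ is therefore at most
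\begin{equation}\label{oneblock}
\frac4\pi e^{-w^3/(2(u+1)^2)}+Ce^{-cd}\le Ce^{-w/2}e^{u-w}.
\end{equation}

Let $\alpha_k$ be the floor of the minimum of $V_i/d$ over $(k-1)b\le i\le kb$, and let $\beta_k$ be the ceiling of the maximum. Set $\alpha_0=\alpha_{-1}=0$ and
\[
\mu_k=\min(\alpha_{k-1},\alpha_{k-2}).
\]
Three consecutive blocks span $3b$ steps, and $L=d(w-2)$. So on $\mathcal D$,
\[
\beta_k\le\mu_k+w\quad(1\le k\le r),\qquad V_n/d\le\mu_{r+1}+w .
\]
Fix the integers $\alpha_k,\beta_k$ for $k\le r$, and apply (\ref{oneblock}) to the first $r$ blocks, using the Markov property. Summing the geometric series in each $\beta_k$, we get
\begin{equation}\label{sumalpha}
E\big[e^{3V_n/(2d)};\mathcal D\big]\le e^{3w/2}(Ce^{-w/2})^r\sum_{\alpha_1,\dots,\alpha_r}\exp\Big\{\frac32\mu_{r+1}+\sum_{k=1}^r(\mu_k-\alpha_k)\Big\}.
\end{equation}
The identity $\min(x,y)=\frac12(x+y-|x-y|)$ gives
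\[
\sum_{k=1}^r(\mu_k-\alpha_k)=-\alpha_r-\frac12\alpha_{r-1}-\frac12\sum_{k=1}^{r-1}|\alpha_k-\alpha_{k-1}| .
\]
Moreover,
\[
\frac32\mu_{r+1}-\alpha_r-\frac12\alpha_{r-1}\le-\frac12|\alpha_r-\alpha_{r-1}| .
\]
The sum in (\ref{sumalpha}) is thus at most $(\sum_{m\in\mathbf Z}e^{-|m|/2})^r\le5^r$. Since $r\ge w$, the right side of (\ref{sumalpha}) is at most $\exp\{-(r+1)(w/2-C)\}$. \qed

\section{Proof of Lemmas \ref{lem:block} and \ref{lem:adm}}

From here on the parameters are those of (\ref{lowpar}).

\begin{proof}[Proof of Lemma \ref{lem:block}]
Take $\delta$ and $g$ from Lemma \ref{lem:bm}, and set $A'=6-\frac12\log\delta$. Since $\log d\le3w$, we have $w\le\frac12\log d+\frac32\log(3w)-A'$. It follows that
\[
g(j/d)+2\le G(j)\qquad\mbox{for all }j\ge0 .
\]
Also $\gamma_1b/d=o(1)$. By (\ref{kmt}) there is a Brownian motion $W$ from $x$ such that $|R_k-W_{k/d}|\le1$ for all $k\le b$, outside an event of probability $Ce^{-cd}$. If $W$ also satisfies the conclusion of Lemma \ref{lem:bm} with $T=b/d$, then $R_b\in J$ and (\ref{blockineq}) holds. So these conditions on $R$ have probability at least
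\[
\tfrac14e^{-\pi^2b/(2dw^2)}-Ce^{-cd}=2p-Ce^{-cd}>p .
\]
The law of $V_1$ has no atoms. We define $\mathcal E_x$ by imposing in addition $V_1\le q(x)$, where $q(x)$ is the least number that makes the probability equal to $p$. The function $q$ is measurable.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:adm}]
Given the past, and provided that all earlier blocks satisfy their conditions in (A1), the next block satisfies its condition with probability exactly $p$. Hence
\[
P({\rm A1})=p^{n/b}=e^{-\gamma_1n}.
\]

Condition (A1) implies (A2). Indeed, put $R_i=w/2+U_i/d$. The bound on $|U_i|$ follows from $-1\le R_i\le w+1$. For $k<l$ in the same block, $R_l-R_k\le G(l-k)$ by (\ref{blockineq}). If instead the block containing $l$ starts at $l_0>k$, then
\[
R_l-R_k\le R_l+1\le G(l-l_0)\le G(l-k).
\]

Next let $\mathcal F$ be an event determined by at most $d$ consecutive steps. These steps meet at most two blocks. We integrate out the later blocks, drop the conditions on the blocks that are met, and use the independence of $\mathcal F$ from the earlier blocks. This gives
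\[
P(\mathcal F\mid{\rm A1})\le p^{-2}P(\mathcal F)\le d^CP(\mathcal F).
\]
By Bernstein's inequality, and since $\gamma_1d\le1$, each inequality in (A3) fails with probability at most $2\exp\{-c(\log d)^{3/2}\}$. By Markov's inequality and Lemma \ref{lem:dens}(ii), each inequality in (A4) fails with probability at most
\[
e^{21d/20}Ef_2(S_2)\le e^{21d/20}3^{-d}\le e^{-cd}.
\]
There are at most $n(d+1)\le d^C$ such inequalities. Given (A1), they therefore all hold with probability $1-o(1)$.
\end{proof}

\section{Proof of Lemma \ref{lem:ext}}\label{sec:ext}

Continue the given sequence by $j$ steps of the comparison walk. These steps contain at least $j/b-2$ complete blocks, and each block satisfies its condition with conditional probability at most $p$. Hence
\begin{equation}\label{survive}
P(\mbox{the continuation satisfies (A1)})\le p^{-2}e^{-\gamma_1j}.
\end{equation}

(i) By (A2), $V$ increases by at most $2d\log d+\gamma_1j$ along an admissible extension. By (\ref{m21}) and (\ref{survive}), the expected number of extensions is at most $d^{2d}p^{-2}\le d^{3d}$.

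(ii) Let $y$ be the displacement from the last point of the sequence to $z$. Then $u=\tau(y)-(d+\gamma_1)j$ is the increment of $U$ along the extension. As in (\ref{Lambda}), the expected number in question is
\begin{equation}\label{detour}
D=e^{d+u+\gamma_1j}\int1\{\mbox{admissible}\}\prod_{k=1}^jf(y_k)\,dy_1\cdots dy_{j-1},
\end{equation}
where $y_j=y-y_1-\dots-y_{j-1}$. We may assume that $y$ satisfies the bounds which (A2)--(A4) impose on a displacement of $j$ steps, since otherwise $D=0$.

If $j=2$, then $u=o(d)$ by (A3). By (A4),
\[
D\le e^{d+o(d)}f_2(y)\le e^{-d/20+o(d)}.
\]

If $j\ge3$, we drop (A4). The remaining conditions involve only the times $t_k=\tau(y_k)$. By (A3), $t_k=d+o(d)$, and so
\[
|t_kB|=t_k^{d-1}/(d-1)!=e^{d+o(d)}.
\]
Insert (\ref{factor}) in (\ref{detour}). By Lemma \ref{lem:dens}(iii), the integral over the space variables is at most $(e/j)^{(d-1)/2}e^{-d+o(d)}$. Then bound $\phi(t_j)$ by $1$, and apply (\ref{survive}) to the integral over $t_1,\dots,t_{j-1}$. Since $p\ge d^{-C}$, we obtain
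\begin{equation}\label{final}
D\le e^{u+o(d)}(e/j)^{(d-1)/2},
\end{equation}
uniformly in $j$.

For $3\le j\le d$, condition (A3) gives
\[
u\le\sqrt{dj}\,(\log d)^{3/4}=o(d\log j)
\]
uniformly, as one sees by treating $j\le\sqrt d$ and $j>\sqrt d$ separately. Because $e<3$, the right side of (\ref{final}) is then at most $j^{-cd}$.

For $d<j\le n$, condition (A2) gives $u\le d\,G(j)\le\frac d2\log j-\frac32d$. So $D\le\sqrt n\,e^{-d+o(d)}$.

In every case $D\le e^{-cd}$. This proves the lemma, and with it Theorem \ref{main}. \qed

\end{document}
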